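\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FPT}{\textsf{FPT}}
\newcommand{\ETH}{\textsf{ETH}}
\newcommand{\CSP}{\textsf{CSP}}
\newcommand{\DkS}{\textsf{D}$k$\textsf{S}}
\newcommand{\MS}{Max-$d$-SAT}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\eps}{\varepsilon}

\title{On Total Parameterized Inapproximability of\\ Densest $k$-Subgraph and 2-CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Densest $k$-Subgraph problem we seek $k$ vertices of a graph that span as
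many edges as possible. An $O(k)$-approximation is trivial, and a basic question
in parameterized approximation is whether \FPT{} time allows a ratio of $o(k)$. A
negative answer was known only under an average-case assumption, the Strongish
Planted Clique Hypothesis. The best published worst-case result excludes ratios
$k^{o(1)}$, assuming Gap-\ETH.

We show that an \FPT{} $o(k)$-approximation for Densest $k$-Subgraph would give,
for every $d$ and every $\eps>0$, a randomized $O(2^{\eps n})$-time algorithm for
exact \MS{} on $n$ variables. The trivial ratio is therefore optimal under a
worst-case hypothesis that contains no gap. The same reduction excludes \FPT{}
ratios $o(k)$ for 2-\CSP{} on $k$ variables, and $o(\sqrt k)$ for Smallest
$k$-Edge Subgraph, Steiner $k$-Forest, and Directed Steiner Network.
\end{abstract}

\section{Introduction}

A parameterized approximation algorithm enjoys two relaxations. It may run in
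time $f(k)\cdot N^{O(1)}$ on inputs of size $N$, and it may return a suboptimal
solution. For some problems, even both relaxations together are believed to give
no asymptotic improvement over a trivial algorithm. Such problems are called
\emph{totally \FPT-inapproximable} \cite{CCK20}; see \cite{FKLM20} for a survey.

A prominent candidate is \emph{Densest $k$-Subgraph} (\DkS). Choosing
$\lfloor k/2\rfloor$ edges gives an $O(k)$-approximation, and no \FPT{} algorithm
with ratio $o(k)$ is known. The problem also controls the approximability of
several others, including Steiner $k$-Forest and Directed Steiner Network.

Building on \cite{Man17}, Chalermsook et al.\ \cite{CCK20} proved that Clique and
Balanced Biclique are totally \FPT-inapproximable under the Gap Exponential Time
Hypothesis (Gap-\ETH). For \DkS{} they excluded only ratios $k^{o(1)}$. Their
no-instances contain no biclique $K_{t,t}$, which still allows about $k^{2-1/t}$
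edges on $k$ vertices. Dinur and Manurangsi \cite{DM18} proposed
$k^{1-o(1)}$-hardness of \DkS{} as a goal. Manurangsi, Rubinstein, and Schramm
\cite{MRS21} then excluded every ratio $o(k)$ under the Strongish Planted Clique
Hypothesis, which says that detecting a planted clique in $G(N,1/2)$ takes time
$N^{\Omega(\log N)}$. In their proof, the sparsity of the no-instances comes from
the randomness of the input graph.

The choice of assumption has since become more pressing. Constant-gap hardness of
parameterized 2-\CSP{} was derived from the Exponential Time Hypothesis (\ETH)
\cite{GLRSW24,GLRSW24b,BKM25}. However, \ETH{} has recently been reported to be
false, and lower bounds are being rebuilt without it \cite{BDF26,KPS26}. Gap-\ETH{}
would fall with it. This leads to the following question.

\begin{center}
\textit{Does total \FPT-inapproximability of Densest $k$-Subgraph follow from\\
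the worst-case hardness of an exact problem?}
\end{center}

We answer it affirmatively, using the following hypothesis.

\begin{hypothesis}\label{hyp}
There are $d\in\N$ and $c_0>0$ such that no bounded-error randomized algorithm
solves \MS{} on $n$ variables exactly in time $O(2^{c_0n})$.
\end{hypothesis}

Hypothesis~\ref{hyp} follows from randomized \ETH. We know of no converse, since
an instance may have $\Theta(n^d)$ clauses and the sparsification lemma
\cite{IPZ01} has no known analogue for exact \MS. It is also far weaker than the
assumption, used in fine-grained complexity, that Max-3-SAT needs time
$2^{(1-o(1))n}$ (see e.g.\ \cite{LVW18}).

\begin{theorem}[See Theorem~\ref{thm:formal} for the underlying reduction]\label{thm:dks}
Assuming Hypothesis~\ref{hyp}, for every function $f$, no
$f(k)\cdot N^{O(1)}$-time algorithm approximates \DkS{} to within a factor $o(k)$.
\end{theorem}

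A related reduction is that of Karthik, Lee, and Manurangsi \cite{KLM24}
from gap $k$-max-coverage to 2-\CSP. Its idea is that a global count can be
turned into local, hard constraints by three moves: replace the universe with
random hashes that record the size of every small union, cut the data into a
number of blocks that depends only on the parameter, and guess the contribution
of each block. They use these moves to transfer a gap between problems. We use
the last two in our first step.

Our proof has three steps, shown in Figure~\ref{fig}. First, we cut a \MS{}
assignment into $m$ blocks and guess their contributions to the objective,
together with a few sums of blocks. This gives a \CSP{} whose gap does not depend
on $m$ (Lemma~\ref{lem:one}). Second, we turn the \CSP{} into a set system with
the following property (Lemma~\ref{lem:two}). In the yes case, some $K$ sets have
a union of size at most $p$. In the no case, \emph{every} $r_*$ sets have a union
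of size at least $(1+\gamma)p$. Third, we apply a hashing similar to that of \cite{KLM24}, with a
hit probability close to one, and join each set to the hashes that miss it. Small
unions then become large common neighborhoods (Lemma~\ref{lem:three}).

Total inapproximability requires $r_*$ and $\gamma$ to be independent of $K$, and
this is the main difficulty. As in \cite{CCK20,DM18}, our sets are assignments to
$K$ overlapping parts of the instance. Two assignments to the same part may be
almost equal, so many of them can have a small union. Encoding each part
separately would prevent this, but would multiply the total length by a factor
that grows with $K$. Instead we use a single Tanner code \cite{Tan81} on the noisy
hypercube. It has constant rate, and yet its restriction to each of $K$ subcubes
is list recoverable, with parameters independent of $K$.

Several other ingredients have earlier sources. Guessing partial sums for
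Max-SAT goes back to Williams \cite{Wil05}. Step~I uses expander codes
\cite{Gal62,SS96}, and its analysis is in the spirit of the tensor testing
argument of Dinur, Sudan, and Wigderson \cite{DSW06}. Our list recovery proof is
inspired by the equivalence-class argument of Hemenway and Wootters \cite{HW18},
with small-set expansion in place of spectral expansion. The union bound over
subgraphs of large minimum degree follows \cite{MRS21}, although we count distinct
elements rather than vertices.

The same question can be asked for other problems. Under Gap-\ETH, Dinur and
Manurangsi \cite{DM18} excluded \FPT{} ratios $k/2^{(\log k)^{1/2+\rho}}$ (for any
$\rho>0$) for 2-\CSP{} on $k$ variables, and $k^{1/4-o(1)}$ for Directed Steiner
Network with $k$ demands. We improve both ratios. The second item below was
previously known under the Strongish Planted Clique Hypothesis \cite{MRS21}.

\begin{theorem}\label{thm:others}
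Assuming Hypothesis~\ref{hyp}, for every function $f$, no
$f(k)\cdot N^{O(1)}$-time algorithm approximates
\begin{enumerate}
\item 2-\CSP{} on $k$ variables to within a factor $o(k)$, even on satisfiable
instances;
\item Smallest $k$-Edge Subgraph, Steiner $k$-Forest, or Directed Steiner Network
to within a factor $o(\sqrt k)$.
\end{enumerate}
\end{theorem}

The first three bounds are tight. The ratios $O(k)$ for 2-\CSP{} and $O(\sqrt k)$
for Smallest $k$-Edge Subgraph are trivial, and Steiner $k$-Forest has a
polynomial-time $O(\sqrt k)$-approximation \cite{GHNR10}. Directed Steiner Network
has a polynomial-time $O(k^{1/2+\eps})$-approximation for every $\eps>0$
\cite{CEGS11}.

Two questions remain open. Our yes-instances contain a large biclique, whereas
those of \cite{MRS21} contain a $k$-clique, and we do not obtain this stronger
promise. We also do not know whether Hypothesis~\ref{hyp} can be replaced by
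$\mathsf{FPT}\ne\mathsf{W}[1]$. For 2-\CSP, that would prove the Parameterized
Inapproximability Hypothesis from this assumption.

\begin{figure}[ht]
\[
\boxed{\text{\MS}}
\xrightarrow{\text{ Lemma~\ref{lem:one} }}
\boxed{\text{Gap \CSP}}
\xrightarrow{\text{ Lemma~\ref{lem:two} }}
\boxed{\text{Gap Min-Union}}
\xrightarrow{\text{ Lemma~\ref{lem:three} }}
\boxed{\text{Gap \DkS}}
\]
\caption{The three reductions. Each takes time $2^{\eps n}\poly(n)$, up to a factor
for the size of its input.}\label{fig}
\end{figure}

\section{Preliminaries}

Throughout, $n$ is the number of variables of the \MS{} instance. The quantities
$d,\eps,K,m$ are constants. The notations $O(\cdot)$, $o(\cdot)$, and $\poly(n)$
refer to $n\to\infty$ and may depend on these constants, and we assume that $n$ is
large. The order of quantifiers in each statement shows which constants are
independent of $K$.

\paragraph{\MS.} The input is a set of clauses, each with at most $d$ literals,
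and a threshold $\tau$. It is a yes-instance if some assignment satisfies at least
$\tau$ clauses. We may assume $d\ge4$.

\paragraph{Densest $k$-Subgraph.} A bipartite graph is \emph{$K$-colored} if each
side is partitioned into $K$ classes. A \emph{colorful biclique} is a copy of
$K_{K,K}$ with one vertex in each class. A graph is \emph{$(r,\ell)$-sparse} if
every nonempty subgraph on at most $\ell$ vertices has a vertex of degree less
than $r$. Deleting such vertices one at a time shows that every nonempty set $S$
of at most $\ell$ vertices spans fewer than $r|S|$ edges.

\paragraph{\CSP.} A \emph{$(w,m,n)$-\CSP} has $m$ variables over the alphabet
$\{0,1\}^{\lceil n/m\rceil}$ and $O(1)$ constraints, whose weights sum to $1$. Each
constraint involves at most $w$ variables and can be evaluated in time $\poly(n)$.
The constraints involving any one variable have total weight at most $w/m$. The
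\emph{value} is the largest weight satisfied by an assignment. In a
\emph{2-\CSP}, the constraints are binary, unweighted, and listed explicitly.

\paragraph{Min-Union.} A \emph{$K$-colored set system} consists of a universe $\U$
and collections $\CS_1,\dots,\CS_K$ of subsets of $\U$. Its \emph{members} are the
pairs $(i,S)$ with $S\in\CS_i$. It is \emph{$p$-compact} if there are
$S_1\in\CS_1,\dots,S_K\in\CS_K$ with $|S_1\cup\dots\cup S_K|\le p$. It is
\emph{$(r,x)$-spread} if the union of any $r$ distinct members has size at least
$x$.

\paragraph{Network design.} Smallest $k$-Edge Subgraph asks for the fewest vertices
that span at least $k$ edges. Steiner $k$-Forest asks for a cheapest subgraph of an
undirected graph that connects at least $k$ pairs from a given list. Directed
Steiner Network asks for a cheapest subgraph of a directed graph that contains a
path for each of $k$ given ordered pairs.

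\paragraph{Probabilistic inequalities.} We use two standard results.

\begin{theorem}[Bounded differences \cite{McD89}]\label{thm:mcd}
Let $X$ be a function of $m$ independent random variables that changes by at most
$c/m$ when one of them changes. Then $\Pr[X\ge\E X+t]\le\exp(-2t^2m/c^2)$ for all
$t>0$.
\end{theorem}

\begin{theorem}[Small-set expansion; see {\cite[Section 9.5]{OD14}}]\label{thm:sse}
Let $Z\ge2$. Let $q$ be uniform in $\{0,1\}^\ell$, and obtain $q'$ by flipping each
bit of $q$ independently with probability $1/Z$. If $A\subseteq\{0,1\}^\ell$ has
density $\nu$, then $\Pr[q,q'\in A]\le\nu^{Z/(Z-1)}$.
\end{theorem}

\section{Reducing \MS{} to Densest $k$-Subgraph}

The reduction behind Theorems~\ref{thm:dks} and~\ref{thm:others} is the following.
It is unconditional.

\begin{theorem}\label{thm:formal}
For every $d\ge4$ and $\eps\in(0,1)$ there is $r\in\N$ such that, for every
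$K\in\N$, there is a randomized algorithm that maps a \MS{} instance to $K$-colored
bipartite graphs $G_1,\dots,G_\Gamma$ with the following properties. The number
$\Gamma$ depends only on the input.
\begin{description}
\item[Running Time and Size:] The algorithm runs in time $O(2^{\eps n})$. In
particular, $\Gamma$ and the size of each $G_j$ are $O(2^{\eps n})$.
\item[Completeness:] For a yes-instance, there is an index $j$ such that $G_j$
contains a colorful biclique with probability $1-o(1)$.
\item[Soundness:] For a no-instance and each index $j$, the graph $G_j$ is
$(r,K^2)$-sparse with probability $1-o(1)$, uniformly in $j$.
\end{description}
\end{theorem}

The first step creates a gap. It does so without lengthening the assignment: the
$m$ variables of the \CSP{} are just the blocks of the original assignment.

\begin{lemma}\label{lem:one}
For every $d\ge4$ and $\eps\in(0,1)$ there are $w,\Delta\in\N$ and $\eta\in(0,1)$
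such that, for every multiple $m$ of $\Delta$, there is a deterministic
$2^{\eps n}\poly(n)$-time algorithm that maps a \MS{} instance to a list of
$(w,m,n)$-\CSP s. For a yes-instance, one of them has value $1$. For a no-instance,
all of them have value at most $1-\eta$.
\end{lemma}

The second step gives a gap for unions. Its soundness holds for all choices of
$r_*$ members, even when they have the same color.

\begin{lemma}\label{lem:two}
For every $\eps,\eta\in(0,1)$ and $w\in\N$ there are $r_*\in\N$ and
$\gamma\in(0,1)$ such that, for every $K$, there are $p,m_0\in\N$ with the
following property. For every $m\ge m_0$, a randomized $2^{\eps n}\poly(n)$-time
algorithm maps a $(w,m,n)$-\CSP{} to an explicitly listed $K$-colored set system.
Its sets have size at most $p$, and $|\U|\le2p\cdot2^{64n/p}$. If the \CSP{} has
value $1$, the system is $p$-compact with probability $1-o(1)$. If it has value at
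most $1-\eta$, the system is $(r_*,(1+\gamma)p)$-spread with probability $1-o(1)$.
\end{lemma}

The last step turns this gap into the difference between a biclique and a locally
sparse graph.

\begin{lemma}\label{lem:three}
For every $\eps,\gamma\in(0,1)$ and $r_*\in\N$ there is $r\in\N$ such that the
following holds for all $K$ and $p$. Given $n$ and a $K$-colored set system of size
$L$, with sets of size at most $p$ and $|\U|\le2p\cdot2^{64n/p}$, a randomized
$L\cdot2^{\eps n}\poly(n)$-time algorithm outputs a $K$-colored bipartite graph
$G$. If the system is $p$-compact, then $G$ contains a colorful biclique with
probability $1-o(1)$. If it is $(r_*,(1+\gamma)p)$-spread, then $G$ is
$(r,K^2)$-sparse with probability $1-o(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Apply all three lemmas with $\eps/4$. Lemma~\ref{lem:one} supplies $w,\Delta,\eta$.
Lemma~\ref{lem:two} then supplies $r_*,\gamma$, and Lemma~\ref{lem:three} supplies
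$r$. None of these depends on $K$. Given $K$, take $p,m_0$ from
Lemma~\ref{lem:two}, and let $m\ge m_0$ be a multiple of $\Delta$. Apply the second
and third reductions to each \CSP{} output by the first. The total time is
$2^{3\eps n/4}\poly(n)$.
\end{proof}

\subsection{Step I: \MS{} $\Rightarrow$ Gap \CSP}

We first record a standard expander construction \cite{Gal62,SS96}.

\begin{claim}\label{cl:exp}
Let $\Delta\ge8$, let $\delta=2^{-14}\Delta^{-2}$, and let $m$ be a multiple of
$\Delta$. There is a list of $8m/\Delta$ subsets of $[m]$, called \emph{checks},
such that each check has size $\Delta$, each element lies in $8$ checks, and every
$U\subseteq[m]$ with $|U|\le\delta m$ meets at least $|U|$ checks in exactly one
element.
\end{claim}

\begin{proof}
Take eight independent random partitions of $[m]$ into groups of size $\Delta$. Fix
$U$ of size $u$ with $1\le u\le\delta m$, and reveal the $8u$ placements of its
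elements one at a time. Call a placement a \emph{repeat} if its group already
contains an element of $U$. Given the past, this has probability at most
$u\Delta/(m-u)\le2u\Delta/m$. With at most $2u$ repeats, at least $4u$ groups meet
$U$ exactly once. The probability that some $U$ has more repeats is at most
\[
\sum_{1\le u\le\delta m}\Big(\frac{em}{u}\Big)^u2^{8u}
\Big(\frac{2u\Delta}{m}\Big)^{2u}\le\sum_{u\ge1}\Big(\frac e{16}\Big)^u<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Choose $\Delta\ge8$ with $16\log_2(\Delta+1)/\Delta\le\eps$, and take $\delta$ and
the checks from Claim~\ref{cl:exp}. Put $w=\max(\Delta,d)$ and $\eta=\delta^d/(4d)$.
For $u\in\Q^m$ and a check $c$, write $u(c)=\sum_{i\in c}u_i$.

Let $h=\lceil n/m\rceil$. After adding dummy variables, split an assignment into
$m$ blocks of $h$ bits. Append to each block a coordinate $*$ with value $1$, so
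that blocks are vectors $y_1,\dots,y_m\in\{0,1\}^h\times\{1\}$. The number of
satisfied clauses is a polynomial $P$ of degree at most $d$, with integer
coefficients whose absolute values sum to $\poly(n)$. Padding each monomial to
degree $d$ with $*$ coordinates gives $d$-linear forms $P_\sigma$ on $\Q^{h+1}$
such that
\[
P(y)=\sum_{\sigma\in[m]^d}P_\sigma(y_{\sigma_1},\dots,y_{\sigma_d}).
\]
We also use the $d$-linear form
\[
\beta(u^1,\dots,u^d)=\sum_{e=1}^hu^1_e\,u^2_e\,(u^3_e-u^3_*)(u^4_e-u^4_*)
\prod_{\ell=5}^du^\ell_*.
\]
If $u\in\Q^{h+1}$ has $u_*=1$, then $\beta(u,\dots,u)=\sum_eu_e^2(u_e-1)^2$, which
vanishes exactly when $u$ is Boolean. Let $\Phi$ be the vector-valued $d$-linear
map whose coordinates are $\beta$ and all the $P_\sigma$.

We output one \CSP{} for each choice of the following guesses.
\begin{itemize}
\item For each check $c$, a vector $z_c\in\{0,\dots,\Delta\}^h\times\{\Delta\}$. It
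is meant to be $\sum_{i\in c}y_i$.
\item A table $T$ that assigns an integer vector $T(i_1,\dots,i_d)$ to each tuple
in $[m]^d$. It is meant to be $\Phi(y_{i_1},\dots,y_{i_d})$, so we need only
entries of absolute value $\poly(n)$. We keep only tables with
\begin{equation}\label{eq:table}
\sum_{\sigma\in[m]^d}T(\sigma)_{P_\sigma}\ge\tau
\qquad\text{and}\qquad T(i,\dots,i)_\beta=0\ \text{ for all }i\in[m].
\end{equation}
\end{itemize}
Since $hm\le2n$, the number of guesses is at most
$(\Delta+1)^{8hm/\Delta}\poly(n)\le2^{\eps n}\poly(n)$.

We allow checks as arguments of $T$, by summing over the blocks in each such
argument. For blocks $y_1,\dots,y_m$ and a check $c$, we set $y_c:=z_c$. For indices
$j_1,\dots,j_d$, each a block or a check, define the error
\[
E_y(j_1,\dots,j_d)=\Phi(y_{j_1},\dots,y_{j_d})-T(j_1,\dots,j_d).
\]
The variables of the \CSP{} are the blocks. There are two families of constraints,
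each with total weight $1/2$, spread uniformly.
\begin{itemize}
\item For each check $c$, we require $\sum_{i\in c}y_i=z_c$.
\item For each $(i_1,\dots,i_d)\in[m]^d$, we require $E_y(j_1,\dots,j_d)=0$ whenever
every $j_\ell$ is either $i_\ell$ or a check.
\end{itemize}
Each variable has weight at most $(\Delta+d)/(2m)\le w/m$, so this is a
$(w,m,n)$-\CSP.

\paragraph{Completeness.} Let $y$ satisfy at least $\tau$ clauses. The intended
guesses satisfy \eqref{eq:table}, and by multilinearity $y$ satisfies every
constraint of the corresponding \CSP.

\paragraph{Soundness.} Suppose that $y$ violates weight less than $\eta$ in one of
the \CSP s. The set $F$ of violated checks has size less than
$2\eta m\le\delta m/2$, and less than a $2\eta$ fraction of the tuple constraints
are violated. We repair $y$ over $\Q$, and then show that the result is a Boolean
solution.

Let $\Lambda$ be the set of $u\in\Q^m$ with at most $\delta m$ nonzero entries and
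with $u(c)=0$ for all $c\notin F$. A check that meets the support of $u\in\Lambda$
exactly once has $u(c)\ne0$, and hence lies in $F$. By Claim~\ref{cl:exp}, $u$ has
at most $|F|$ nonzero entries. As $2|F|\le\delta m$, the set $\Lambda$ is a
subspace. A generic vector of $\Lambda$ is nonzero on the union $B$ of all the
supports, so $|B|\le|F|<2\eta m$.

The same argument shows that the functionals $u\mapsto u(c)$, for $c\in F$, have no
common nonzero root in $\Lambda$. Choose $F'\subseteq F$ such that
$u\mapsto(u(c))_{c\in F'}$ is a bijection from $\Lambda$ to $\Q^{F'}$. In each of
the $h$ ordinary coordinates, add a vector of $\Lambda$ to $y$ so that the checks in
$F'$ become satisfied. Call the result $y'$. It agrees with $y$ outside $B$, its
$*$ coordinates equal $1$, and it satisfies every check outside $F\setminus F'$.
Call these checks \emph{good}.

Let $C=\{u\in\Q^m:u(c)=0\text{ for all good }c\}$. A vector of $C$ with at most
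$\delta m$ nonzero entries lies in $\Lambda$ and vanishes on $F'$, so it is zero. By
induction on $t\ge1$, it follows that a nonzero array on $[m]^t$ whose axis-parallel
lines all lie in $C$ has more than $(\delta m)^t$ nonzero entries.

We now prove by induction on $t$ that $E_{y'}$ vanishes whenever $t$ arguments are
blocks and the other $d-t$ are good checks. For $t=0$, the error does not depend on
the assignment, and it vanishes because some tuple constraint is satisfied. For
$t\ge1$, fix the check arguments and consider the resulting array on $[m]^t$. For a
good check $c$, multilinearity and the induction hypothesis give
\[
\sum_{i\in c}E_{y'}(\dots,i,\dots)=E_{y'}(\dots,c,\dots)=0.
\]
So in each coordinate of $\Phi$, every axis-parallel line of the array lies in $C$.
On the other hand, an entry is zero if its $t$ blocks avoid $B$ and extend to a
$d$-tuple whose constraint $y$ satisfies. The fraction of nonzero entries is
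therefore less than $2\eta d+2\eta\le\delta^d\le\delta^t$, so the array is zero.

Taking $t=d$ gives $\Phi(y'_{i_1},\dots,y'_{i_d})=T(i_1,\dots,i_d)$ for all tuples.
By \eqref{eq:table}, $y'$ is Boolean and $P(y')\ge\tau$.
\end{proof}

\subsection{Step II: Gap \CSP{} $\Rightarrow$ Gap Min-Union}

This subsection proves Lemma~\ref{lem:two}. Choose $s\ge1$ with
$\alpha:=2^{-s}\le\eps/140$, and set
\[
Z=16s,\qquad \zeta=32^{-Z-1},\qquad M=128/\zeta,\qquad
\xi=(\zeta\,2^{-M-2})^Z,\qquad \gamma=\frac{\eta}{64w}.
\]
Choose integers $r_0,r_1$ with $(1-\alpha^w)^{r_0}\le\gamma$ and
$r_1>2^{2^{M+1}/\xi}$, and let $r_*=r_0r_1$. All these constants are fixed before
$K$.

\paragraph{The noise graph.} Let $Q=(\{0,1\}^s)^K$. For $i\in[K]$, let $Q_i$ be the
subcube on which the $i$-th group of $s$ bits is zero. It has density $\alpha$.

Define a bipartite multigraph on $V=Q\times\{0,1\}$ as follows. For each $q\in Q$
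and $\omega\in[Z]^{sK}$, there is an edge from $(q,0)$ to $(q',1)$, where $q'$ is
obtained by flipping the bits of $q$ at which $\omega$ equals $1$. The graph is
regular of degree $D=Z^{sK}$, and it has $p:=|Q|D$ edges. Let
$V_i=Q_i\times\{0,1\}$, and write $\mu(A)=|A|/|Q|$ for $A\subseteq V$. We need two
properties.
\begin{itemize}
\item[(G1)] At most $sD/Z=D/16$ edges at a vertex of $V_i$ leave $V_i$.
\item[(G2)] At most $p\cdot\mu(A)^{1+1/Z}$ edges have both endpoints in $A$.
\end{itemize}
The first is a union bound over $s$ bits. The second is Theorem~\ref{thm:sse},
applied to the projection of $A$ to $Q$.

\paragraph{Types.} We give each \CSP{} variable a \emph{type} in $Q$. Color $i$
\emph{sees} a variable if its type lies in $Q_i$, and sees a constraint if it sees
all its variables. We require the following.
\begin{itemize}
\item[(T1)] Each type is given to at most $2m/|Q|$ variables.
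\item[(T2)] For any $r_0$ colors, the constraints seen by none of them have weight
at most $\eta/2$.
\end{itemize}
For independent uniform types, the weight in (T2) has expectation at most
$(1-\alpha^w)^{r_0}\le\eta/4$. Changing one type changes it by at most $w/m$. By
Theorem~\ref{thm:mcd} and a union bound, (T1) or (T2) fails with probability at most
\[
|Q|\exp(-2m/|Q|^2)+2^K\exp(-\eta^2m/(8w^2)).
\]
Choose $m_0$ so that this is less than $1$ for all $m\ge m_0$. We find suitable
types by exhaustive search.

\paragraph{Local codes.} Let $b=\lceil64n/p\rceil$ and $\Sigma=\{0,1\}^b$. A
\emph{word} at a vertex $v$ gives a symbol of $\Sigma$ to each of the $D$ edges at
$v$. If $v=(q,0)$, it also gives a value to each variable of type $q$. By (T1),
these values occupy at most $4n/|Q|\le Db/16$ bits.

Mark each word at each vertex independently with probability $\theta=2^{-Db/4}$. A
marked word is \emph{legal} if every other marked word at the same vertex differs
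from it on at least $D/8$ edges. In particular, distinct legal words at a vertex
differ on at least $D/8$ edges.

\begin{claim}\label{cl:local}
Each of the following holds with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] For all $v\in V$ and $1\le\lambda\le r_1$, any $\lambda$ distinct legal
words at $v$ contain more than $\lambda D/8$ distinct pairs (edge, symbol).
\item[(b)] A given assignment to the \CSP{} variables can be extended by edge symbols
so that the word at every vertex is legal.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Count the $\lambda$-tuples of words at $v$ that contain at most $\lambda D/8$
pairs. Such a tuple is determined by its variable values, the equality pattern on
each edge, and at most $\lambda D/8$ symbols. So there are at most
$2^{\lambda Db/16}\lambda^{\lambda D}2^{\lambda Db/8}$ of them. A tuple of distinct
words is entirely marked with probability $2^{-\lambda Db/4}$. The product of these
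two quantities is $o(1)$, and there are $O(1)$ choices of $v$ and $\lambda$.

(b) Let $X$ count the choices of edge symbols for which all $|V|$ words are marked.
Take two independent uniform choices, and let $A$ be the set of vertices at which
their words coincide. A fixed vertex set $A_0$ touches at least $D|A_0|/2$ edges, so
$\Pr[A=A_0]\le2^{-bD|A_0|/2}=\theta^{2|A_0|}$. Hence
\[
\frac{\E[X^2]}{(\E X)^2}=\E\big[\theta^{-|A|}\big]
\le\sum_{A_0\subseteq V}\theta^{|A_0|}=(1+\theta)^{|V|}=1+o(1).
\]
By Chebyshev's inequality, $X\ge\E X/2$ with probability $1-o(1)$.

Let $X'$ count those choices counted by $X$ in which some word is not legal. At most
$2^{Db/16}2^D2^{Db/8}$ words differ from a given word on fewer than $D/8$ edges.
Given that the $|V|$ words of a choice are marked, each other word is still marked
with probability $\theta$. Thus $\E X'\le|V|\,2^{D-Db/16}\,\E X=o(\E X)$. By
Markov's inequality, $X'<\E X/2$ with probability $1-o(1)$. So $X>X'$ with
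probability $1-o(1)$.
\end{proof}

\paragraph{The set system.} The universe $\U$ consists of all pairs (edge, symbol),
so $|\U|=p2^b\le2p\cdot2^{64n/p}$. A \emph{label of color $i$} gives a value to each
variable seen by $i$, and a symbol to each edge with an endpoint in $V_i$. It must
satisfy every constraint seen by $i$, and its word at every vertex of $V_i$ must be
legal. For each label, we put its set of pairs (edge, symbol) into $\CS_i$. Distinct
labels of one color have different words at some vertex, and so give different
sets. We may therefore identify members with labels.

We have $pb\le65n$ and $|Q|\ge1/\alpha$. A word thus has at most $69\alpha n$ bits,
and a label has at most $2\alpha pb+4\alpha n\le134\alpha n$ bits. Comparing all
pairs of words and listing all labels takes time
$2^{138\alpha n}\poly(n)\le2^{\eps n}\poly(n)$.

\paragraph{Completeness.} Extend a satisfying assignment by
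Claim~\ref{cl:local}(b). Its restrictions are labels of all $K$ colors. They use at
most one symbol per edge, so their union has size at most $p$.

\paragraph{Soundness.} Assume that the \CSP{} has value at most $1-\eta$ and that
Claim~\ref{cl:local}(a) holds. Any $r_0r_1$ distinct labels include either $r_1$
labels of one color, or labels of $r_0$ different colors.
Claims~\ref{cl:same} and~\ref{cl:diff} below handle these two cases, and so complete
the proof of Lemma~\ref{lem:two}. We begin by showing that a local difference between
two labels must spread.

\begin{claim}\label{cl:dist}
Two distinct labels of color $i$ have different symbols on at least $\zeta p$ edges
with both endpoints in $V_i$.
\end{claim}

\begin{proof}
Let $x$ be the number of such edges. Let $A\ne\emptyset$ be the set of vertices of
$V_i$ at which the two words differ. At each $v\in A$ the labels differ on at least
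$D/8$ edges, and by (G1) at least $D/16$ of these stay in $V_i$. Both endpoints of
each of the $x$ edges lie in $A$. By (G2),
\[
p\cdot\mu(A)/32=|A|D/32\le x\le p\cdot\mu(A)^{1+1/Z}.
\]
Therefore $\mu(A)\ge32^{-Z}$, and $x\ge\zeta p$.
\end{proof}

\begin{claim}\label{cl:same}
Any $r_1$ distinct labels of one color have a union of size at least $2p$.
\end{claim}

\begin{proof}
Let $\mathcal L$ be such a set of labels, of color $i$. Each $v\in V_i$ partitions
$\mathcal L$ according to the word at $v$. Let $\lambda_v$ be the number of parts.
An edge has at most two endpoints in $V_i$, so by Claim~\ref{cl:local}(a) the union
has size at least $\frac D{16}\sum_v\lambda_v$. It suffices to show that
$\sum_v\lambda_v\ge32|Q|$. Suppose otherwise.

Call $v\in V_i$ \emph{heavy} if $\lambda_v>M$, and \emph{light} otherwise. Fewer
than $32|Q|D/M=\zeta p/4$ edges touch a heavy vertex. For $Y\subseteq\mathcal L$,
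let $A_Y$ be the set of light vertices at which $Y$ is a union of parts. A light
vertex lies in at most $2^M$ of these sets, so
\begin{equation}\label{eq:mass}
\sum_{Y\subseteq\mathcal L}\mu(A_Y)\le2^{M+1}.
\end{equation}
Call $Y$ \emph{popular} if $\mu(A_Y)>\xi$. At most $2^{M+1}/\xi$ sets are popular.
By the choice of $r_1$, there are distinct labels $\ell,\ell'\in\mathcal L$ that
belong to exactly the same popular sets.

Consider an edge with two light endpoints on which $\ell$ and $\ell'$ differ. Let
$Y$ be the set of labels in $\mathcal L$ that agree with $\ell$ on this edge. The
symbol of an edge is part of the word at each endpoint, so both endpoints lie in
$A_Y$. Since $Y$ contains $\ell$ but not $\ell'$, it is not popular. By (G2) and
\eqref{eq:mass}, the number of such edges is at most
\[
p\sum_{Y\text{ not popular}}\mu(A_Y)^{1+1/Z}\le p\cdot\xi^{1/Z}\,2^{M+1}=\zeta p/2.
\]
Hence $\ell$ and $\ell'$ differ on fewer than $3\zeta p/4$ edges inside $V_i$. This
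contradicts Claim~\ref{cl:dist}.
\end{proof}

\begin{claim}\label{cl:diff}
Any $r_0$ labels of different colors have a union of size at least $(1+\gamma)p$.
\end{claim}

\begin{proof}
Call a type $q$ \emph{disputed} if two of the labels give different values to some
variable of type $q$. Assign to each variable its value in any label that contains
it, or an arbitrary value if there is none. This assignment satisfies every
constraint that is seen by one of the $r_0$ colors and has no variable of a disputed
type.

The assignment violates weight at least $\eta$. By (T2), constraints of weight at
least $\eta/2$ must contain a variable of a disputed type. So there are at least
$\eta m/(2w)$ such variables, and by (T1) at least $\eta|Q|/(4w)$ disputed types.

For each disputed $q$, two of the labels have distinct legal words at $(q,0)$. Thus
at least $D/8$ edges at $(q,0)$ receive two or more symbols. These edge sets are
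disjoint for different $q$, so there are at least $\eta p/(32w)=2\gamma p$ such
edges in total. An edge receives no symbol only if its endpoint $(q,0)$ lies outside
all $r_0$ sets $V_i$. There are at most $(1-\alpha)^{r_0}p\le\gamma p$ such edges.
The union therefore has size at least $p-\gamma p+2\gamma p$.
\end{proof}

\subsection{Step III: Gap Min-Union $\Rightarrow$ Densest $k$-Subgraph}

The random variables below resemble those of the universe reduction in
\cite[Section 3.1]{KLM24}. We use a different range of probabilities, and we keep
the non-incidences as edges.

\begin{proof}[Proof of Lemma~\ref{lem:three}]
Let $r=\max(r_*,\lceil256/(\eps\gamma)\rceil)$ and $W=2^{\lceil\eps n/p\rceil}$.
Then $2^{\eps n}\le W^p=O(2^{\eps n})$ and $|\U|=O(W^{64/\eps})$. Construct $G$ as
follows.
\begin{itemize}
\item The left vertices are the members of the set system, with their colors.
\item The right side has $K$ classes, each with $nW^p$ vertices.
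\item Each right vertex \emph{accepts} each element of $\U$ independently with
probability $1/W$. It is adjacent to a member if it accepts every element of that
member.
\end{itemize}
The running time is as claimed. Note that a right vertex is adjacent to all of
$S_1,\dots,S_t$ with probability exactly $W^{-|S_1\cup\dots\cup S_t|}$.

\paragraph{Completeness.} Take members of all $K$ colors whose union has size at most
$p$. A given right class contains no common neighbor of them with probability at most
$(1-W^{-p})^{nW^p}\le e^{-n}$. So a colorful biclique exists with probability at
least $1-Ke^{-n}$.

\paragraph{Soundness.} A \emph{candidate} is a nonempty bipartite graph $H$, on at
most $K^2$ of the vertices of $G$, with minimum degree at least $r$. We show that
with probability $1-o(1)$ no candidate is a subgraph of $G$.

Let $t$ be the size of the union of the left vertices of $H$, and let $j\ge1$ be the
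number of its right vertices. For a right vertex $v$ of $H$, let $t_v$ be the size of
the union of its neighbors in $H$. Then
\[
\Pr[H\subseteq G]=W^{-\sum_vt_v}.
\]
We bound $\sum_vt_v$ from below in two ways. Each right vertex has at least $r_*$
neighbors, so $t_v\ge(1+\gamma)p$. Each of the $t$ elements lies in a left vertex
with at least $r$ neighbors, so it contributes to at least $r$ of the numbers $t_v$.
Hence
\[
\sum_vt_v\ \ge\ \Theta:=\max\big\{(1+\gamma)pj,\ rt\big\}.
\]

Next we count the candidates with given $t\le pK^2$ and $j\le K^2$. There are at most
$|\U|^t=O(W^{64t/\eps})$ choices for the union of the left vertices. Once this union
is fixed, at most $K2^t=O(1)$ members lie inside it, so there are only $O(1)$ choices
for the left vertices themselves. There are at most $(KnW^p)^j$ choices for the right
vertices, and $O(1)$ choices for the edges. The expected number of these candidates
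that appear in $G$ is thus at most $\poly(n)\cdot W^{64t/\eps+pj-\Theta}$. By the
choice of $r$, and since $\gamma<1$ and $\Theta\ge p$,
\[
\frac{64t}{\eps}+pj-\Theta
\le\Big(\frac{64}{\eps r}+\frac1{1+\gamma}-1\Big)\Theta
\le\Big(\frac\gamma4-\frac\gamma2\Big)\Theta\le-\frac{\gamma p}4.
\]
Summing over the $O(1)$ pairs $(t,j)$ bounds the failure probability by
$\poly(n)\cdot2^{-\eps\gamma n/4}=o(1)$.
\end{proof}

\begin{remark}
Only Step~I uses the structure of \MS. Steps~II and~III apply to any family of
$(w,m,n)$-\CSP s with constant arity and gap. So Theorems~\ref{thm:dks}
and~\ref{thm:others} also hold if, for some $w,\eta,c_0>0$ and infinitely many $m$,
no randomized $O(2^{c_0n})$-time algorithm distinguishes value $1$ from value at most
$1-\eta$.
\end{remark}

\section{Inapproximability of Densest $k$-Subgraph and Related Problems}

In this section we deduce Theorems~\ref{thm:dks} and~\ref{thm:others}. Let
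$\mathsf{Gap}(K,r)$ be the problem of distinguishing $K$-colored bipartite graphs that
contain a colorful biclique from those that are $(r,K^2)$-sparse.

\begin{lemma}\label{lem:gap}
Assume Hypothesis~\ref{hyp}. For every $c\ge1$ there is $r$ such that, for every $K$,
no bounded-error randomized algorithm solves $\mathsf{Gap}(K,r)$ on $N$-vertex graphs
in time $O(N^c)$.
\end{lemma}

\begin{proof}
Take $d\ge4$ and $c_0<1$ from the hypothesis. Put $\eps=c_0/(c+2)$, and take $r$ from
Theorem~\ref{thm:formal}. Suppose that for some $K$ there is such an algorithm, and
reduce its error to $1/10$. Run the reduction $\Theta(n)$ times independently, and
apply the algorithm to every graph produced. Accept if, for some index $j$, a majority
of the copies of $G_j$ are accepted.

By a Chernoff bound and a union bound over the $O(2^{\eps n})$ indices, this decides
\MS{} with error $o(1)$. The running time is $O(n2^{(c+1)\eps n})=O(2^{c_0n})$, a
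contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dks}]
Suppose that an $f(k)N^c$-time algorithm has ratio $\rho(k)=o(k)$. Take $r$ from
Lemma~\ref{lem:gap}, fix $K\ge2$ with $\rho(2K)\le K/(2r)$, and run the algorithm with
$k=2K$. If the graph has a colorful biclique, the output spans at least
$K^2/\rho(2K)\ge2Kr$ edges. If the graph is $(r,K^2)$-sparse, every $2K$ vertices span
fewer than $2Kr$ edges. Since $f(2K)$ is a constant, this solves $\mathsf{Gap}(K,r)$
in time $O(N^c)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:others}]
We use the standard reductions of \cite{DK99,HJ06,MRS21}. Each maps an instance $G$ of
$\mathsf{Gap}(K,r)$, with $K\ge2$, to an instance of size $O(N^2)$ with a gap of at
least $K/(2r)$. We answer no if $G$ has two opposite classes with no edge between them,
so all instances below are feasible.

\paragraph{2-\CSP.} Create one variable for each of the $k=2K$ classes, ranging over
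the vertices of that class. For each left class and each right class, require that the
two chosen vertices be adjacent. A colorful biclique satisfies all $K^2$ constraints.
If $G$ is sparse, every assignment satisfies fewer than $2Kr$ of them.

\paragraph{Smallest $k$-Edge Subgraph.} Take $k=K^2$. A colorful biclique is a solution
with $2K$ vertices. If $G$ is sparse, any set spanning $K^2$ edges has more than
$K^2/r$ vertices.

\paragraph{Steiner $k$-Forest.} Take a star with unit costs whose leaves are the
vertices of $G$. Let the demand pairs be the edges of $G$, and let $k=K^2$. A solution
is a set of leaves that spans $K^2$ edges of $G$, so the same bounds apply.

\paragraph{Directed Steiner Network.} Orient the edges of $G$ from left to right, at
cost zero. Add a source $s_i$ with a unit-cost arc to each vertex of the $i$-th left
class. Add a sink $t_j$ with a unit-cost arc from each vertex of the $j$-th right
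class. The demands are the $k=K^2$ pairs $(s_i,t_j)$. A colorful biclique gives a
solution of cost $2K$. In any solution, the vertices of $G$ whose unit-cost arcs are
bought span at least $K^2$ edges. If $G$ is sparse, the cost therefore exceeds $K^2/r$.

\medskip
The gap $K/(2r)$ equals $k/(4r)$ for 2-\CSP{} and $\sqrt k/(2r)$ for the other three
problems. The constant $r$ is fixed before $K$. So for large enough $K$, an algorithm
as in the theorem would contradict Lemma~\ref{lem:gap}.
\end{proof}

\end{document}
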